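\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\tP}{\widetilde P}

\begin{document}
\title{Large data scattering at the scaling regularity\\ for defocusing Hartree equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing Hartree equation with potential $|x|^{-\gamma}$ in $\R^d$, for $d\ge5$ and $18/5<\gamma<4$. We prove that it is globally well-posed in the scale-invariant space $\dot H^{\gamma/2-1}$, and that every solution of finite mass scatters. We assume no smallness, no symmetry and no a priori bound on the critical norm. The proof combines the bilinear virial estimate with an exponentially small bound on the production of high frequencies.
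\begin{center}R\'esum\'e\end{center}
Pour $d\ge5$ et $18/5<\gamma<4$, l'\'equation de Hartree d\'efocalisante de potentiel $|x|^{-\gamma}$ est globalement bien pos\'ee dans l'espace critique $\dot H^{\gamma/2-1}(\R^d)$, sans hypoth\`ese de taille ni de sym\'etrie, et toute solution de masse finie est asymptotiquement libre.
\end{abstract}

\section{Introduction}
The Cauchy theory of defocusing Schr\"odinger equations rests on two families of estimates. Strichartz inequalities \cite{KT} solve the equation locally in time, down to the regularity dictated by scaling \cite{CW}. Virial identities provide global information: the interaction Morawetz inequality of \cite{CKSTT1}, and the bilinear identities of Planchon--Vega \cite{PV} and Colliander--Grillakis--Tzirakis \cite{CGT}, bound a space-time norm of $|u|^2$ by the mass and the $\dot H^{1/2}$ norm. With conservation of energy, they give short proofs of scattering in $H^1$ between the mass-critical and the energy-critical exponents, for power nonlinearities \cite{PV} as well as for Hartree equations \cite{GV10}. For the latter, the original proofs are in \cite{GV00,Nak}.

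One expects that $H^1$ may be replaced by the scale-invariant Sobolev space. Theorems of this kind are available when the critical norm is controlled by a conservation law; see \cite{CKSTT2,Do1}, and \cite{MXZ3} for the energy-critical Hartree equation. In between, one has conditional results, which assume that the critical norm stays bounded \cite{KM,Mu}, and subcritical results, which go back to \cite{Bo,CKSTT1}. The latter were recently brought arbitrarily close to scaling by Su and Zhao \cite{SZ}, who treat the cubic equation in $H^s(\R^3)$ for all $s>1/2$ and leave the critical case open; see also \cite{MMSZ}. For Hartree equations, \cite{MXZ2} covers $2<\gamma<3$ and $s>4(\gamma-2)/(3\gamma-4)$. Unconditional results at a critical regularity which is not conserved are due to Dodson, for the radial cubic wave equation \cite{Do2}, and for the cubic Schr\"odinger equation with data in an $L^p$-based space, $p<2$ \cite{Do3}.

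Here we reach the scaling exponent for
\begin{equation}\label{H}
i\partial_tu+\Delta u=\cN(u):=(|x|^{-\gamma}*|u|^2)u,\qquad u_{|t=0}=u_0,\qquad x\in\R^d,
\end{equation}
when $d\ge5$ and $18/5<\gamma<4$. With $s=\gamma/2-1\in(4/5,1)$, we prove that \emph{every datum in $\dot H^s$ has a global solution, and every datum in $H^s$ has a solution which scatters} (Theorems \ref{thG} and \ref{thS}). To our knowledge, this is the first large data theorem without symmetry, for an equation of Schr\"odinger type, in a critical $L^2$-based Sobolev space whose norm is not controlled by a conservation law. The argument has three parts.
\begin{itemize}
\item The low frequency part of the potential $|x|^{-\gamma}*|u|^2$ is too large in $L^{d/2}$ to be a perturbation. By local conservation of mass, however, it moves slowly. We deduce global Strichartz and decay estimates for the waves which cross it.
\item The high frequency part of $u$ splits into two pieces. The first obeys the same Strichartz bounds as a free wave. The second may be present at all times, but its size at frequency $K$ is $O(e^{-c\sqrt K})$. Summing it over time costs only a power of the mass, by the bilinear virial estimate.
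\item Consequently, the energy below frequency $N$ is almost conserved as soon as the critical norm of the datum near that frequency is $o((\log N)^{-1/2})$. Every datum in $\dot H^s$ has such frequencies, because $\sum 1/k$ diverges.
\end{itemize}
We fall short of the full conjecture in two respects. The range of $\gamma$ is restricted, and the cubic equation on $\R^3$ is not covered (Remark \ref{remrange}). For data of infinite mass, we obtain global existence but not scattering.

Several tools are borrowed. Truncated energies come from \cite{Bo,CKSTT1}, global Strichartz bounds for part of the spectrum from \cite{Do1}, and frequency envelopes from \cite{Tao}. Weighted $L^2$ estimates for potentials are used as in \cite{RV}, the Galilean vector field as in \cite{GV79}, Gevrey weights as in \cite{FT}, and unit frequency cubes as in \cite{WZG}. The exponential bound is an analogue, for continuous spectrum, of the freezing of fast degrees of freedom in classical mechanics \cite{BGG}.

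\section{Main results}
\subsection{The Hartree equation in $\R^d$}
Throughout, $d\ge5$ and $18/5<\gamma<4$, and implicit constants depend only on $d$ and $\gamma$. Set
$$
\eps=4-\gamma\in(0,\tfrac25),\quad s=1-\tfrac\eps2,\quad 2^*=\tfrac{2d}{d-2},\quad 2_*=\tfrac{2d}{d+2},\quad q=\tfrac{2d}{d-4}.
$$
We write $L^\alpha L^r$ for $L^\alpha_tL^r_x$, and $S=L^\infty L^2\cap L^2L^{2^*}$. The letters $K,L,M,N$ denote powers of $2$. The multiplier $P_{\le M}$ has a smooth radial symbol, equal to $1$ for $|\xi|\le M$ and to $0$ for $|\xi|\ge2M$. We set $P_M=P_{\le M}-P_{\le M/2}$, $f_M=P_Mf$, and
$$
P=1-P_{\le1},\qquad \tP=1-P_{\le1/4}.
$$
The multipliers $\Box_n$, $n\in\mathbb Z^d$, form a smooth partition of unity by translates of one symbol, subordinate to the cubes $n+[-1,1]^d$.

The scaling $u\mapsto\lambda^{(d+2-\gamma)/2}u(\lambda^2t,\lambda x)$ preserves \eqref{H} and the $\dot H^s$ norm. Let $r_1=6d/(3d-4)$ and $X(I)=L^3(I;\dot H^{s,r_1})$. The Hardy--Littlewood--Sobolev inequality and the Leibniz rule give
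$$
\|\cN(u)\|_{L^1\dot H^\sigma}\lesssim\|u\|_X^2\|u\|_{L^3\dot H^{\sigma,r_1}},\qquad 0\le\sigma\le1,
$$
and hence the usual local theory \cite{CW,MXZ1}. Each $u_0\in\dot H^s$ has a unique maximal solution in $C([0,T^*);\dot H^s)\cap X_{\rm loc}$, which depends continuously on $u_0$. If $u_0\in H^\sigma$, $s\le\sigma\le1$, the solution stays in $H^\sigma$ and its mass is conserved. If $\|u\|_{X([0,T^*))}<\infty$, then $T^*=\infty$ and $u$ scatters in $\dot H^s$; it scatters in $H^s$ if $u_0\in H^s$.

We also use the bilinear virial estimate: for $u_0\in H^s$,
\begin{equation}\label{vir}
\big\||\nabla|^{\frac{3-d}2}|u|^2\big\|_{L^2([0,T]\times\R^d)}\lesssim\|u_0\|_2\sup_{[0,T]}\|u\|_{\dot H^{1/2}}.
\end{equation}
This is the estimate of \cite{PV,CGT}, proved for Hartree equations in \cite{GV10} (see also \cite{MXZ2}). It passes from $H^1$ to $H^s$ solutions by approximation. It comes from differentiating $\iint|x-y||u(x)|^2|u(y)|^2$ twice in time. The nonlinearity contributes a positive multiple of
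$$
\iiint\Big(\frac{x-y}{|x-y|}-\frac{z-y}{|z-y|}\Big)\cdot\frac{x-z}{|x-z|^{\gamma+2}}\,|u(x)|^2|u(y)|^2|u(z)|^2,
$$
which is nonnegative by convexity of the norm.

\subsection{The linear equation with a slow potential}
Let $r_0=d/(d-1)$ and $L_0=2^{-6}$.
\begin{definition}
A complex valued function $W$ on $[0,T]\times\R^d$ is a \emph{slow potential of size $a$} if $W=\sum_{L\le L_0}W_L$, where $W_L(t)$ has Fourier support in $|\xi|\le2L$ and
\begin{equation}\label{slow}
\|W_L\|_{L^\infty L^{r_0}}+L^{-2}\|\partial_tW_L\|_{L^\infty L^{r_0}}\le aL^{3-\eps-d}.
\end{equation}
\end{definition}
By Bernstein's inequality,
\begin{equation}\label{Wr}
\|W_L\|_{L^\infty L^r}\lesssim aL^{2-\eps-d/r},\qquad r_0\le r\le\infty.
\end{equation}
Thus $W$ and its spatial derivatives are bounded, but $\|W_L\|_{d/2}$ may grow like $L^{-\eps}$ as $L\to0$.

\begin{theorem}\label{thL}
There is $a_0>0$ with the following property. Let $W$ be a slow potential of size at most $a_0$, let $F$ have Fourier support in $n'+[-1,1]^d$, and let
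\begin{equation}\label{lin}
(i\partial_t+\Delta)\phi=P(W\phi)+F,\qquad\phi(0)=0.
\end{equation}
Define $p$ by $\frac1p=\frac12+\frac{14}{9d}$. Then, uniformly in $T$, $n$, $n'$ and $2\le\alpha\le\infty$,
\begin{align}
\|\Box_n\phi\|_S&\lesssim e^{-|n-n'|}\|F\|_{L^2L^{2_*}},\label{L1}\\
\|\Box_n\phi\|_{L^\alpha L^{9/2}}&\lesssim e^{-|n-n'|}\|F\|_{L^\alpha L^p}.\label{L2}
\end{align}
\end{theorem}
\begin{remark}
The important case is $\alpha=\infty$. It says that a weak source, acting for an arbitrarily long time, cannot build up a wave which the potential then refocuses.
\end{remark}

\subsection{An a priori bound at the scaling regularity}
Given $K$, set
$$
m(\xi)=\min\big(|\xi|,\;K^{1/4}|\xi|^{3/4}\big).
$$
Since $3/4<s<1$, the multiplier $m(D)$ maps $\dot H^s$ to $L^2$.

\begin{theorem}\label{thA}
There are $\eta\in(0,1)$ and $K_0$ with the following property. Let $K\ge K_0$, let $u$ solve \eqref{H} on $[0,T]$ with $u_0\in\dot H^s$, and let $\mu=1+\|u_0\|_2\in[1,\infty]$. Assume that
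\begin{gather}
(1+\|u_0\|_{\dot H^s})\,\|m(D)u_0\|_2+\|Pu_0\|_{\dot H^s}\le\eta^2,\label{hyp1}\\
B:=\min(T^{1/2},\mu^3)\le e^{\sqrt K/50}.\label{hyp2}
\end{gather}
Then $\|m(D)u\|_{L^\infty L^2}+\|Pu\|_{L^\infty\dot H^s}\le\eta$, and
\begin{equation}\label{concl}
\|u\|_{X([0,T])}\lesssim\min\big(\|u_0\|_{\dot H^s}+K(1+T),\ \mu^3\big).
\end{equation}
\end{theorem}
\begin{remark}
This is not a small data statement, since $\|u_0\|_{\dot H^s}$ is arbitrary. After rescaling, the large part of the datum lies at frequencies far below $1$, where its dynamics is fully nonlinear.
\end{remark}

\section{Applications}
\subsection{Global existence}
\begin{theorem}\label{thG}
Let $d\ge5$, $18/5<\gamma<4$ and $s=\gamma/2-1$. For every $u_0\in\dot H^s(\R^d)$, the solution of \eqref{H} is global. It belongs to $C(\R;\dot H^s)$, and to $X(I)$ for every bounded interval $I$.
\end{theorem}

\subsection{Scattering}
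\begin{theorem}\label{thS}
Under the same assumptions, let $u_0\in H^s(\R^d)$. Then $u\in L^\infty(\R;H^s)\cap X(\R)$, and there are $u_\pm\in H^s$ such that
$$
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta}u_\pm\|_{H^s}=0.
$$
\end{theorem}
\begin{remark}\label{remrange}
The bounds we obtain depend on the profile of $u_0$, through the choice of a good frequency. The condition $\eps<2/5$ comes from Proposition \ref{key} with $d=5$, and we do not expect it to be sharp. The cubic equation on $\R^3$ has the scaling of $\eps=1$. There, both the gain in Lemma \ref{smooth} and the exponent in $e^{-c\sqrt K}$ are insufficient.
\end{remark}

\section{Proofs of the linear estimates}
\subsection{A weighted smoothing estimate}
Fix a nonzero Schwartz function $\chi$ with $\hat\chi$ supported in $|\xi|\le1/2$, and let $\Phi=\langle x\rangle^{-d-1}*|\chi|^2$. Then $\Phi\sim\langle x\rangle^{-d-1}$ and $\hat\Phi$ is supported in the unit ball. Let $\Phi_L=L^d\Phi(L\,\cdot)$.

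\begin{lemma}\label{smooth}
Let $W$ be a slow potential of size $a$, and let $L\le L_0$. There is a weight $w(t,x)\ge0$ which obeys the bound \eqref{Wr}, such that $|W_L|+L^{-1}|\nabla W_L|\lesssim w$ and
\begin{equation}\label{ws}
\iint w\,|e^{it\Delta}\tP f|^2\,dx\,dt\lesssim aL^{1-\frac1d-\eps}\|f\|_2^2.
\end{equation}
\end{lemma}
\begin{proof}
Cut $[0,T]$ into consecutive intervals $I_j$ of length $L^{-2}$, the last one possibly shorter. Let $g_j(x)=\sup_{t\in I_j}|W_L(t,x)|$. By \eqref{slow} and the fundamental theorem of calculus, $\|g_j\|_{r_0}\lesssim aL^{3-\eps-d}$. Set $w=\Phi_L*g_j$ on $I_j$. Young's inequality gives \eqref{Wr} for $w$. The pointwise bound holds because $W_L$ is reproduced by convolution with a Schwartz function at scale $1/L$.

Split frequency space into cubes of diameter $L$. Since $w(t)$ has Fourier support in $|\xi|\le L$, only nearby cubes interact in \eqref{ws}. We may therefore assume that $\hat f$ is supported in one cube, with center $\xi_0$ and $|\xi_0|\ge1/8$. Let $\beta$ be a bump function adapted to this cube. The kernel $k$ of $e^{it\Delta}\beta(D)^2$ satisfies
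$$
|k(t,x)|\lesssim L^d\langle L^2t\rangle^{-d/2}\Big(1+\frac{L|x-2t\xi_0|}{\langle L^2t\rangle}\Big)^{-2}.
$$
Let $\mathcal K_{jj'}$ be space-time convolution with $k$, from $I_{j'}\times\R^d$ to $I_j\times\R^d$, and let $\nu=1+|j-j'|$. As $|\xi_0|\gtrsim1$,
$$
\sup_x\int_{I_j-I_{j'}}|k(t,x)|\,dt\lesssim L^{d-1}\nu^{1-d/2},
$$
and this bounds the norm of $\mathcal K_{jj'}:L^1_xL^2_t\to L^\infty_xL^2_t$. On $L^2_xL^2_t$ the norm is at most $L^{-2}$, by unitarity. We interpolate with weight $1/r_0$ on the first bound. Since $w$ does not depend on time on each interval, H\"older's inequality in $x$ gives
\begin{align*}
\|w^{1/2}\mathcal K_{jj'}w^{1/2}\|_{L^2\to L^2}&\lesssim aL^{3-\eps-d}\big(L^{d-1}\nu^{1-d/2}\big)^{1-\frac1d}L^{-\frac2d}\\
&=aL^{1-\frac1d-\eps}\,\nu^{-\frac{(d-1)(d-2)}{2d}}.
\end{align*}
The last exponent is at most $-6/5$, so we may sum over $j-j'$. The $TT^*$ argument gives \eqref{ws}.
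\end{proof}

\subsection{Retarded estimates}
Let $\cD F(t)=\int_{t_0}^te^{i(t-\tau)\Delta}\tP F(\tau)\,d\tau$, for any fixed $t_0\in[0,T]$.

\begin{proposition}\label{key}
If $W$ is a slow potential of size $a$, then
$$
\|\cD(W\phi)\|_S\lesssim a\|\phi\|_{L^2L^{2^*}},\qquad\|\cD(\phi\nabla W)\|_S\lesssim a\|\phi\|_{L^2L^q}.
$$
\end{proposition}
\begin{proof}
By symmetry we consider $t>t_0$. Fix $L$, and let $F=W_L\phi$ (case $j=1$) or $F=\phi\nabla W_L$ (case $j=2$), so that $|F|\lesssim L^{j-1}w|\phi|$. For a time interval $I$, let $Y(I)$ be the norm of $\phi$ in $L^2(I;L^r)$, where $\frac1r=\frac12-\frac jd$. Set
$$
\delta=\frac{d-1}{2d}-\eps>0.
$$
Since $d/4\ge r_0$, H\"older's inequality and \eqref{Wr} give
$$
\|w^{1/2}\phi\|_{L^2(I;L^2)}\le\|w\|_{L^\infty L^{d/(2j)}}^{1/2}Y(I)\lesssim a^{1/2}L^{1-j-\eps/2}Y(I).
$$
By \eqref{ws} and duality,
\begin{equation}\label{hom}
\Big\|\int_Ie^{-i\tau\Delta}\tP F(\tau)\,d\tau\Big\|_2\lesssim aL^\delta Y(I).
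\end{equation}
This settles the $L^\infty L^2$ norm. Using \eqref{Wr} with the exponents $d/j$ and $d/(2+j)$, we also have
\begin{equation}\label{crude}
\|F\|_{L^2(I;L^2)}\lesssim aL^{1-\eps}Y(I),\qquad\|F\|_{L^2(I;L^{q'})}\lesssim aL^{-1-\eps}Y(I).
\end{equation}

For the $L^2L^{2^*}$ norm we use a Whitney decomposition of $\{\tau<t\}$. First take the region where $\tau$ and $t$ lie in equal or adjacent unit intervals. By the $L^1L^2\to L^2L^{2^*}$ Strichartz estimate and \eqref{crude}, it contributes $O(aL^{1-\eps})Y([0,T])$.

The rest is a disjoint union of rectangles $I\times I'$, where $I$ and $I'$ are dyadic intervals of the same length $\Lambda\ge1$, at distance $\sim\Lambda$. For each $\Lambda$, a given interval occurs $O(1)$ times. Let $\Gamma(t)=\int_Ie^{i(t-\tau)\Delta}\tP F\,d\tau$. By \eqref{hom} and the endpoint Strichartz estimate,
$$
\|\Gamma\|_{L^2(I';L^{2^*})}\lesssim aL^\delta Y(I).
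$$
On the other hand, the dispersive estimate and \eqref{crude} give $\|\Gamma(t)\|_q\lesssim\Lambda^{-3/2}aL^{-1-\eps}Y(I)$ for $t\in I'$. Since $\|\Gamma\|_{2^*}^2\le\|\Gamma\|_2\|\Gamma\|_q$, we get from \eqref{hom} that
$$
\|\Gamma\|_{L^2(I';L^{2^*})}\lesssim aL^{-1}\Lambda^{-1/4}Y(I).
$$
We sum in $\ell^2$ over the rectangles of a given size, and then over $\Lambda$. The total is $O(aL^\delta\log(1/L))Y([0,T])$, which is summable over $L\le L_0$.
\end{proof}

\subsection{Decay, and proof of Theorem \ref{thL}}
We first prove \eqref{L1} and \eqref{L2} without the exponential factor. Since $W$ is bounded, $\phi$ has finite $S$ norm on $[0,T]$. As $P=P\tP$, Proposition \ref{key} and Strichartz estimates give, for small $a_0$ and any source $F$,
\begin{equation}\label{str}
\|\phi\|_S\lesssim\|F\|_{L^2L^{2_*}}.
\end{equation}

Fix $(t_1,x_1)$. Let $\psi$ solve the adjoint problem
$$
(i\partial_t+\Delta)\psi=\overline W\,P\psi,\qquad\psi(t_1)=\Box_n^*\delta_{x_1},
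$$
so that $|\Box_n\phi(t_1,x_1)|=|\int_0^{t_1}\langle F,\psi\rangle\,dt|$. Uniformly in $n$, we have $\|\langle x-x_1\rangle\psi(t_1)\|_2\lesssim1$. The right-hand side of the equation has frequencies $|\xi|\ge1/2$, so it is unchanged by $\tP$. Hence $\|\psi\|_S\lesssim1$, as above.

The vector field $J=x-x_1+2i(t-t_1)\nabla$ commutes with $i\partial_t+\Delta$. Therefore
$$
(i\partial_t+\Delta)J\psi=\overline W\,PJ\psi+\overline W\,[x,P]\psi+2i(t-t_1)(\nabla\overline W)P\psi.
$$
Each term on the right has frequencies $|\xi|\ge1/2$, and $[x,P]$ is bounded on all Lebesgue spaces. Moreover $J=2i(t-t_1)e^{i\vartheta}\nabla e^{-i\vartheta}$ with $\vartheta=|x-x_1|^2/(4(t-t_1))$, so Sobolev embedding gives
$$
|t-t_1|\,\|\psi(t)\|_q\lesssim\|J\psi(t)\|_{2^*}.
$$
The norm $\|J\psi\|_S$ is finite on $[0,t_1]$, because $W$ and $\nabla W$ are bounded. Proposition \ref{key} now gives $\|J\psi\|_S\lesssim1+a_0\|J\psi\|_S$. For small $a_0$ we conclude that
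\begin{equation}\label{decay}
\|(t-t_1)\psi\|_{L^2L^q}\lesssim1.
\end{equation}

Suppose that $F$ is supported in $\Lambda\le t_1-t\le2\Lambda$, with $\Lambda\ge1$. By \eqref{str} and \eqref{decay},
$$
\|\Box_n\phi(t_1)\|_2\lesssim\|F\|_{L^2L^{2_*}},\qquad\|\Box_n\phi(t_1)\|_\infty\lesssim\Lambda^{-1}\|F\|_{L^2L^{q'}}.
$$
Interpolation, with weight $5/9$ on the second bound, gives
$$
\|\Box_n\phi(t_1)\|_{9/2}\lesssim\Lambda^{-5/9}\|F\|_{L^2L^p}.
$$
If $F$ is supported in $0\le t_1-t\le1$ and has its frequencies in a cube, the same bound holds with $\Lambda=1$, by \eqref{str} and Bernstein's inequality. For $F$ as in the theorem, extended by $0$ to negative times, we obtain
$$
\|\Box_n\phi(t_1)\|_{9/2}\lesssim\sum_{\Lambda=1,2,4,\dots}\Lambda^{-5/9}\Big(\int_{t_1-2\Lambda}^{t_1}\|F(t)\|_p^2\,dt\Big)^{1/2}.
$$
The $L^\alpha$ norm of each term is $O(\Lambda^{1/2-5/9})\|F\|_{L^\alpha L^p}$, and the series converges.

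It remains to gain the exponential factor when $n\ne n'$. Let $\theta=(n-n')/|n-n'|$ and $W^\theta=e^{\theta\cdot D}W$. The symbol $e^{\theta\cdot\xi}$ acts on each $W_L$ as convolution with a kernel of bounded $L^1$ norm. So $W^\theta$ is a slow potential of size $O(a_0)$. For functions with compact Fourier support, $e^{\theta\cdot D}(Wf)=W^\theta e^{\theta\cdot D}f$. We apply this to each term of the Duhamel series for \eqref{lin}, and find
$$
\Box_n\phi=e^{-\theta\cdot D}\Box_n\phi^\theta,
$$
where $\phi^\theta$ solves \eqref{lin} with potential $W^\theta$ and source $e^{\theta\cdot D}F$. On the cubes at $n$ and $n'$, the two multipliers have norms $O(e^{-\theta\cdot n})$ and $O(e^{\theta\cdot n'})$ in every Lebesgue space. The estimates already proved, applied to $\phi^\theta$, complete the proof of Theorem \ref{thL}.

\section{Control of the high frequencies for the nonlinear equation}
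We prove Theorem \ref{thA} in Sections \ref{s1}--\ref{s4}, and deduce Theorems \ref{thG} and \ref{thS} in Section \ref{s5}. Implicit constants do not depend on $\eta$, $K$ or $T$. We choose $\eta$ small, and then $K_0$ large.

\subsection{Decomposition of the solution}\label{s1}
Let $\kappa_L=P_L(|x|^{-\gamma})$, so that $\|\kappa_L\|_r\lesssim L^{\gamma-d/r}$ for $1\le r\le\infty$. Set
$$
\cT_L(f_1,f_2,f_3)=\big(\kappa_L*(f_1\bar f_2)\big)f_3,\qquad\cN^\sharp(f)=\sum_{L>L_0}\cT_L(f,f,f),
$$
and let $W_L=\kappa_L*|u|^2$ and $W=\sum_{L\le L_0}W_L$. Then $\cN(u)=Wu+\cN^\sharp(u)$. The kernel $\kappa^\sharp=\sum_{L>L_0}\kappa_L$ is integrable, since $\gamma<d$.

Let $\ell=P_{\le1}u$ and $h=Pu$. Regarding $\ell$ and $W$ as given, we define $G$ by
\begin{equation}\label{eqG}
(i\partial_t+\Delta)G=P\big(Wb+\cN^\sharp(b)\big),\qquad b=\ell+G,\qquad G(0)=0.
\end{equation}
Then $R=h-G$ satisfies $u=b+R$ and
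\begin{equation}\label{eqR}
(i\partial_t+\Delta)R=P\big(WR+\cN^\sharp(b+R)-\cN^\sharp(b)\big),\qquad R(0)=Pu_0.
\end{equation}
Both $G$ and $R$ have frequencies $|\xi|\ge1$.

Let $\omega_n=e^{\sqrt{|n|}}$, and let $\mathcal G$ be the space with norm $\sum_n\omega_n\|\Box_nf\|_2$. The weight $\omega_n$ is submultiplicative. The functions $W$ and $\ell$ have compact Fourier support, with $W\in L^\infty$ and $\ell\in L^{2^*}$. Also $P(W\ell)=P(W\tP\ell)$, with $\tP\ell\in L^2$. Estimating each factor of $\cN^\sharp$ in $L^6$, we see that the right-hand side of \eqref{eqG} is a locally Lipschitz function of $G\in\mathcal G$. So $G$ exists for as long as its $\mathcal G$ norm stays bounded.

On an interval $[0,T']\subset[0,T]$ where $G$ exists, let
$$
A_\alpha=\sum_n\omega_n\|\Box_nG\|_{L^\alpha L^{9/2}},\qquad\alpha=2,\infty.
$$
These quantities are finite and continuous in $T'$. We make the bootstrap assumption
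\begin{equation}\label{boot}
\|m(D)u\|_{L^\infty L^2}+\|h\|_{L^\infty\dot H^s}+\|R\|_{L^\infty\dot H^s}+A_\infty\le\eta
\end{equation}
on $[0,T']$. It holds for small $T'$, by \eqref{hyp1}. We will show that it implies the same bound with $O(\eta^2)$ in place of $\eta$, together with a bound on $G$ in $\mathcal G$. It then holds on all of $[0,T]$. From \eqref{boot} we have, at each time,
\begin{equation}\label{basic}
\|\nabla\ell\|_2+\|\ell\|_{2^*}+\|h\|_{H^s}+\|G\|_2\lesssim\eta.
\end{equation}

\begin{lemma}
Under \eqref{boot}, $W$ is a slow potential of size $O(\eta^2)$ on $[0,T']$.
\end{lemma}
\begin{proof}
Note that $3-\eps-d=\gamma-d-1$ and $\frac1{r_0}=\frac12+\frac1{2^*}$. By \eqref{basic}, the functions $\nabla|\ell|^2$ and $\ell\bar h$ are $O(\eta^2)$ in $L^{r_0}$, and $|h|^2$ is $O(\eta^2)$ in $L^1$. Their contributions to $\|W_L\|_{r_0}$ are $O(\eta^2)$ times $L^{\gamma-d-1}$, $L^{\gamma-d}$ and $L^{\gamma-d+1}$ respectively.

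Local conservation of mass gives $\partial_tW_L=-2\nabla\kappa_L*\operatorname{Im}(\bar u\nabla u)$. So it suffices to show that $P_{\le1}(\bar u\nabla u)$ is $O(\eta^2)$ in $L^{r_0}$. This is clear for $\bar\ell\nabla\ell$. The term $\bar h\nabla\ell$ is $O(\eta^2)$ in $L^1$, and $\bar\ell\nabla h=\nabla(\bar\ell h)-h\nabla\bar\ell$. Finally $\|P_{\le1}(\bar h\nabla h)\|_1\lesssim\|h\|_{H^{1/2}}^2$, because only comparable frequencies interact. Bernstein's inequality completes the proof.
\end{proof}

\subsection{Exponential decay of $G$}\label{s2}
The function $G$ solves \eqref{lin} with source $F=P(W\ell+\cN^\sharp(b))$. Let $\cF_\alpha=\sum_n\omega_n\|\Box_nF\|_{L^\alpha L^p}$. We have $\sum_n\omega_ne^{-|n-n'|}\lesssim\omega_{n'}$ and $p<2_*$. Theorem \ref{thL} and Bernstein's inequality therefore give
\begin{equation}\label{AF}
A_\alpha\lesssim\cF_\alpha,\qquad\sum_n\omega_n\|\Box_nG\|_S\lesssim\cF_2.
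\end{equation}

\begin{lemma}\label{gev}
Under \eqref{boot}, $\cF_\infty\lesssim\eta^3$ and $\cF_2\lesssim B$.
\end{lemma}
\begin{proof}
Interpolating between $\|G\|_2\lesssim\eta$ and $A_\infty\le\eta$, we find $\|\Box_nG\|_{L^\infty L^{10/3}}\lesssim\eta\,\omega_n^{-18/25}$. Since $2^*\le10/3$, \eqref{basic} also bounds $\ell$ in $L^{10/3}$ and $L^{9/2}$. Hence
\begin{equation}\label{coef}
\sum_n\omega_n^{1/2}\big(\|\Box_nG\|_{L^\infty L^{10/3}}+\|\Box_n\ell\|_{L^\infty L^{10/3}}\big)\lesssim\eta.
\end{equation}

Decompose the three factors of $\cN^\sharp(b)$ into unit cubes, and label them so that $|n_1|\ge|n_2|,|n_3|$. The product lives in $O(1)$ cubes $n$. For these, concavity of the square root gives
$$
\sqrt{|n|}\le\sqrt{|n_1|}+\tfrac12\sqrt{|n_2|}+\tfrac12\sqrt{|n_3|}+O(1).
$$
We put the factor $n_1$ in $L^{9/2}$ and the other two in $L^{10/3}$. As $\kappa^\sharp\in L^1$, the product lies in $L^{45/37}$. Since $\frac{37}{45}>\frac{73}{90}\ge\frac1p$, Bernstein's inequality takes us to $L^p$. By \eqref{coef}, $\cN^\sharp(b)$ contributes $O(\eta^2(\eta+A_\infty))=O(\eta^3)$ to $\cF_\infty$.

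The term $P(W\ell)=P(W\tP\ell)$ lives in $O(1)$ cubes. By \eqref{Wr},
$$
\|W\tP\ell\|_p\le\|W\|_{9d/14}\|\tP\ell\|_2\lesssim\eta^3\sum_{L\le L_0}L^{\frac49-\eps}\lesssim\eta^3.
$$
Thus $\cF_\infty\lesssim\eta^3$, and consequently $\cF_2\lesssim T^{1/2}$.

Now let $\mu<\infty$. By conservation of mass and \eqref{basic}, $\|u\|_{H^{1/2}}\lesssim\mu$. The virial estimate \eqref{vir} gives, for every $L$,
\begin{equation}\label{virL}
\|\kappa_L*|u|^2\|_{L^2L^2}\lesssim L^{\frac{5-d}2-\eps}\mu^2,\qquad\|\ell\|_{L^4L^4}^2\lesssim\|\Phi*|u|^2\|_{L^2L^2}\lesssim\mu^2.
\end{equation}
Here we used $|\ell|^2\lesssim\Phi*|u|^2$, which follows from the Cauchy--Schwarz inequality. By Bernstein's inequality,
$$
\|W\|_{L^2L^{9d/14}}\lesssim\mu^2\sum_{L\le L_0}L^{\frac{17}{18}-\eps}\lesssim\mu^2.
$$
Also $\|\cN^\sharp(\ell)\|_{L^2L^1}\lesssim\|\ell\|_{L^4L^4}^2\|\ell\|_{L^\infty L^2}\lesssim\mu^3$. So $W\ell$ and $\cN^\sharp(\ell)$ contribute $O(\mu^3)$ to $\cF_2$.

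Every other term of $\cN^\sharp(\ell+G)$ contains a factor $G$. We put the factor $\Box_nG$ with the largest $|n|$ in $L^2L^{9/2}$, and use \eqref{coef} for the other two. If this factor is not the highest of the three, then all three indices are $O(1)$ and the weights play no role. These terms contribute $O(\eta^2A_2)$. Hence $\cF_2\lesssim\mu^3+\eta^2A_2$, and \eqref{AF} gives $\cF_2\lesssim\mu^3$.
\end{proof}

By \eqref{AF}, $A_\infty\lesssim\eta^3$ and $G$ stays bounded in $\mathcal G$. For large $M$ we have $\|G_M\|_S\lesssim Be^{-\sqrt M/2}$. So \eqref{hyp2} gives, for $K_0$ large,
\begin{equation}\label{tiny}
\sum_{M\ge K/64}M\|G_M\|_S\lesssim Be^{-\sqrt K/20}\le\eta^2.
\end{equation}

\subsection{Strichartz bounds for $R$}\label{s3}
We need one multilinear estimate. Define
\begin{align*}
\{f\}_L&=\inf_{f=f'+f''}\big(\|f'\|_2+L^{-1}\|f''\|_{2^*}\big),\\
[f]_L&=\inf_{f=f'+f''}\big(\{f'\}_L+L^{1-\frac d2}\|f''\|_d\big)\le\{f\}_L.
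\end{align*}
Littlewood--Paley multipliers are bounded for both norms. If $r_i\ge2$ and $\sum_i1/r_i\ge1$, the inequalities of Young and H\"older give
$$
|\langle\cT_L(f_1,f_2,f_3),f_4\rangle|\lesssim L^\gamma\prod_{i=1}^4L^{\frac d{r_i}-\frac d2}\|f_i\|_{r_i}.
$$
Since $2/2^*+2/d=1$, it follows that, for any ordering $(i,j,k,l)$ of the four indices,
\begin{equation}\label{quad}
|\langle\cT_L(f_1,f_2,f_3),f_4\rangle|\lesssim L^\gamma\{f_i\}_L\{f_j\}_L[f_k]_L[f_l]_L.
\end{equation}
In particular, as $\gamma-2=2s$, for any ordering $(i,j,k)$ of $1,2,3$,
\begin{equation}\label{tri}
\|\cT_L(f_1,f_2,f_3)\|_{2_*}\lesssim\|f_i\|_{2^*}\cdot L^s[f_j]_L\cdot L^s[f_k]_L.
\end{equation}
By Bernstein's inequality and $d/2-1\ge3/2$,
\begin{equation}\label{bern}
[f]_L\lesssim\min(1,M/L)^{3/2}\|f\|_2\quad\text{if $f$ has frequencies }|\xi|\lesssim M.
\end{equation}

Summing \eqref{bern} over dyadic pieces gives $\sum_LL^{2s}[R]_L^2\lesssim\|R\|_{\dot H^s}^2$. For $b$, the bound $A_\infty\le\eta$ and \eqref{basic} give $\|b\|_d\lesssim\eta$, and $\|b_M\|_d\lesssim\eta M^{-10}$ for $M\ge1$. Therefore, at each time and for $M\ge1$,
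\begin{equation}\label{l2}
\sum_{L>L_0}L^{2s}\big([R]_L^2+[b]_L^2\big)\lesssim\eta^2,\qquad\sum_{L>L_0}L^s[b_M]_L\lesssim\eta M^{-10}.
\end{equation}

Let $\rho_M=\|R_M\|_S$ for $M\ge1$. Expand $\cN^\sharp(b+R)-\cN^\sharp(b)$ into trilinear terms, each of which contains a factor $R$. We group them according to the highest dyadic frequency $M'$ among the three factors, counting all frequencies below $1$ as $M'=1$. Only $M'\gtrsim M$ contributes to the output at frequency $M$. There are two cases.
\begin{itemize}
\item The highest factor is $R_{M'}$. We put it in $L^2L^{2^*}$. By \eqref{tri} and \eqref{l2}, the term is $O(\eta^2\rho_{M'})$ in $L^2L^{2_*}$.
\item The highest factor is $b_{M'}$. We put one factor $R$ in $L^2L^{2^*}$, and obtain the bound $O(\eta^2M'^{-10}\sum_{M''}\rho_{M''})$.
\end{itemize}
The term $P_MP(WR)$ involves only frequencies $\sim M$ of $R$, and is handled by Proposition \ref{key}. Thus \eqref{eqR} gives
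$$
\rho_M\lesssim\|P_MPu_0\|_2+\eta^2\sum_{M'\gtrsim M}\rho_{M'}+\eta^2M^{-10}\sum_{M'}\rho_{M'}.
$$
Let $\lambda(M)$ be either $M^s$ or $m(M)$. Then $(M'/M)^{3/4}\le\lambda(M')/\lambda(M)\le M'/M$ for $M'\ge M$. The sequence $\lambda(M)\rho_M$ lies in $\ell^2$, by the local theory and \eqref{AF}. Schur's test and \eqref{hyp1} yield
\begin{equation}\label{Rb}
\sum_{M\ge1}\big(M^{2s}+m(M)^2\big)\rho_M^2\lesssim\eta^4.
\end{equation}
In particular $\|R\|_{L^\infty\dot H^s}\lesssim\eta^2$. For $M\ge K/64$ we have $u_M=R_M+G_M$. So \eqref{tiny} and \eqref{Rb} give
\begin{equation}\label{high}
\sum_{M\ge K/64}\big(M^{2s}+m(M)^2\big)\|u_M\|_S^2\lesssim\eta^4.
\end{equation}

\subsection{The truncated energy}\label{s4}
Let $Q=P_{\le K}$, $v=Qu$ and $y=\partial_tv=i\Delta v-iQ\cN(u)$. The energy
$$
E(v)=\frac12\|\nabla v\|_2^2+\frac14\int(|x|^{-\gamma}*|v|^2)|v|^2
$$
satisfies
\begin{equation}\label{dE}
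\frac d{dt}E(v)=\operatorname{Re}\langle\cN(v)-Q\cN(u),y\rangle.
\end{equation}
By the Hardy--Littlewood--Sobolev inequality, its second term is $O(\|v\|_{\dot H^{\gamma/4}}^4)$, and hence $O(\|v\|_{\dot H^s}^2\|\nabla v\|_2^2)$. So $E(v(0))\lesssim\eta^4$, by \eqref{hyp1}.

Write $u=u'+u''$ with $u'=P_{\le K/32}u$, and set $H=\eta^2/K$. By \eqref{high}, $\|u''\|_{L^2L^{2^*}}\lesssim H$. Splitting $u$ at frequency $L$ and using \eqref{boot}, we have
\begin{equation}\label{uL}
\{u\}_L\lesssim\frac\eta{m(L)}\quad\text{for all }L,\qquad\{u\}_L\lesssim\eta L^{-s}\quad\text{for }L\ge1.
\end{equation}
Hence $L^\gamma\{u\}_L^2$ is $O(\eta^2L^{2-\eps})$ for $L\le K$, and $O(\eta^2L^2)$ for $L>K$.

We first estimate $y$. By duality, \eqref{quad} and \eqref{bern},
\begin{equation}\label{QN}
\|Q\cN(u)\|_2\lesssim\eta^3\sum_{L\le K}L^{1-\eps}+\eta^3\sum_{L>K}\frac{L^2}{m(L)}\Big(\frac KL\Big)^{3/2}\lesssim\eta^3K.
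\end{equation}
Thus $\|y\|_{L^\infty L^2}\lesssim\eta K$. Next let $y''=(1-P_{\le K/4})y$. Since $\cN(u')$ has frequencies $|\xi|\le3K/16$, each term of $\cN(u)$ which contributes to $y''$ contains a factor $u''$. We test against $g\in L^{2_*}$, and use $\|Qg\|_2\lesssim K\|g\|_{2_*}$ and $\{u''\}_L\le L^{-1}\|u''\|_{2^*}$. This gives
$$
\|y''\|_{L^2L^{2^*}}\lesssim K^2H+\eta^2KH\Big(\sum_{L\le K}L^{1-\eps}+\sum_{L>K}L\Big(\frac KL\Big)^{3/2}\Big)\lesssim K^2H.
$$

We now insert $u=u'+u''$ and $v=u'+Qu''$ in \eqref{dE}, integrate in time, and sort the terms by the number of factors $u''$.
\begin{itemize}
\item The terms with no such factor cancel, because $Q\cN(u')=\cN(u')$.
\item In the terms with at least two, we put two of them in $L^2L^{2^*}$. By \eqref{quad}, \eqref{bern} and \eqref{uL}, the result is at most a constant times
$$
H^2\sum_LL^{2-\eps}\frac\eta{m(L)}\min\Big(1,\frac KL\Big)^{3/2}\eta K\lesssim\eta^2K^{2-\eps}H^2.
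$$
\item The terms with exactly one are commutators of $Q$ with an operator which shifts frequencies by at most $K/8$, up to a reflection. Such a commutator vanishes unless the input and output frequencies both exceed $7K/8$. So we may replace $y$ by $y''$, and $u''$ by $f=(1-P_{\le K/4})u''$.

If $f$ stands inside the convolution, only $L\sim K$ contributes. Then \eqref{tri} and \eqref{uL} give the bound $O(\eta^2K^{-\eps}\cdot H\cdot K^2H)$.

Otherwise the term is $\langle[V',Q]f,y''\rangle$, with $V'=|x|^{-\gamma}*|u'|^2$. We have $\|[V',Q]f\|_{2_*}\lesssim K^{-1}\|\nabla V'\|_{d/2}\|f\|_{2^*}$, and
$$
\|\nabla V'\|_{d/2}\lesssim\sum_{L\lesssim K}L^{1-\eps}\|u'\|_{2^*}^2\lesssim\eta^2K^{1-\eps}.
$$
This gives the same bound.
\end{itemize}
The total increment of $E(v)$ is therefore $O(\eta^2K^{2-\eps}H^2)=O(\eta^6)$. Since the equation is defocusing, $\|\nabla v\|_{L^\infty L^2}\lesssim\eta^2$.

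We use this bound for $|\xi|\le K$, and \eqref{high} for $|\xi|>K$. We obtain
$$
\|m(D)u\|_{L^\infty L^2}+\|h\|_{L^\infty\dot H^s}\lesssim\eta^2.
$$
Together with \eqref{Rb} and $A_\infty\lesssim\eta^3$, this improves \eqref{boot}, which therefore holds on $[0,T]$.

It remains to prove \eqref{concl}. By \eqref{Rb}, \eqref{AF}, Lemma \ref{gev} and the Littlewood--Paley inequality, $\|h\|_X\lesssim1+B$. The low frequency part solves $(i\partial_t+\Delta)\ell=P_{\le1}\cN(u)$. By \eqref{QN} and Strichartz estimates, $\|\ell\|_X\lesssim\|u_0\|_{\dot H^s}+KT$.

If $\mu<\infty$, then \eqref{virL} and Bernstein's inequality give
$$
\|W\|_{L^2L^d}+\|\kappa^\sharp*|u|^2\|_{L^2L^2}\lesssim\mu^2.
$$
Multiplying by $u\in L^\infty L^2$, we find $\|P_{\le1}\cN(u)\|_{L^2L^{2_*}}\lesssim\mu^3$. Hence $\|\ell\|_X\lesssim\|\ell\|_S\lesssim\mu^3$. This completes the proof of Theorem \ref{thA}.

\subsection{Global existence and scattering}\label{s5}
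Let $u_0\in\dot H^s$, and let $u$ be the maximal solution on $[0,T^*)$. Negative times are handled by time reversal. Define
$$
c_N^2=\int\min\Big(\Big(\frac{|\xi|}N\Big)^\eps,\Big(\frac N{|\xi|}\Big)^{2s-\frac32}\Big)|\xi|^{2s}|\hat u_0(\xi)|^2\,d\xi.
$$
Both exponents are positive, so $\sum_Nc_N^2\lesssim\|u_0\|_{\dot H^s}^2$. As $\sum1/k$ diverges, there is a sequence of dyadic $N\to\infty$ along which
$$
c_N^2\log N\to0.
$$
For such $N$, choose a dyadic $K\sim(\log N)^{1/\eps}$, let $N_0=N/K$, and rescale:
$$
\tilde u(t,x)=N_0^{-(d+2-\gamma)/2}u(N_0^{-2}t,N_0^{-1}x).
$$
The $\dot H^s$ and $X$ norms are unchanged. Along the sequence,
$$
\|m(D)\tilde u(0)\|_2^2\sim K^\eps c_N^2\sim c_N^2\log N\to0,
$$
and $\|P\tilde u(0)\|_{\dot H^s}\to0$ because $N_0\to\infty$. So \eqref{hyp1} holds for large $N$. Moreover $1/(2\eps)>5/4$, so $e^{\sqrt K/50}$ eventually exceeds every power of $N$.

Suppose that $T^*<\infty$. The lifespan of $\tilde u$ is $N_0^2T^*\le N^2T^*$. For one large $N$ in the sequence, \eqref{hyp2} then holds for all $T<N_0^2T^*$. By \eqref{concl}, $\|u\|_{X([0,T^*))}<\infty$, which contradicts the local theory. This proves Theorem \ref{thG}.

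Suppose now that $u_0\in H^s$. Then $\|\tilde u(0)\|_2=N_0^s\|u_0\|_2\le N\|u_0\|_2$. For one large $N$ in the sequence, \eqref{hyp2} holds for all $T>0$. By \eqref{concl}, $\|u\|_{X([0,\infty))}<\infty$. Hence $u$ is bounded in $H^s$ and scatters there, which proves Theorem \ref{thS}.

\end{document}
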